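\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\bC{{\mathbb C}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\bQ{{\mathbb Q}}
\def\bP{{\mathbb P}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\def\cP{{\mathcal P}}
\def\cY{{\mathcal Y}}
\def\fh{{\mathfrak h}}
\def\sd{{\mathsf d}}
\def\sH{{\mathsf H}}
\def\eps{\varepsilon}
\def\dw{\partial_{\bar w}}
\newcommand{\jb}[1]{\langle #1\rangle}
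\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Oka hyperk\"ahler manifolds]{Hyperk\"ahler manifolds of non-maximal Picard rank are Oka}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact irreducible hyperk\"ahler manifold with $b_2\geq6$ is Oka whenever its Picard rank is not maximal. No assumption is made on the dimension or the deformation type. In particular every nonprojective such manifold is Oka, and in every local Kuranishi family the Oka locus contains a dense open set with countable complement. The main step is a stability theorem: if a projective hyperk\"ahler manifold has a Lagrangian fibration preserved by a parabolic automorphism, then all its small deformations are Oka, including those on which the fibration disappears.
\end{abstract}

\maketitle

\section{Introduction}
A complex manifold $W$ is called Oka if holomorphic maps to $W$ defined near a compact convex subset of $\bC^k$ are always uniform limits, on that subset, of entire maps $\bC^k\to W$. Forstneri\v c showed that this condition implies the Oka principle, with approximation and interpolation, for maps from Stein manifolds to $W$ \cite{F06,FBook}. The classical sufficient condition is the existence of a dominating spray \cite{Gromov}, and sprays usually come from group actions or fibrations. Hyperk\"ahler manifolds are therefore a severe test for the theory. A very general one has no nonzero vector field, no fibration and no compact curve.

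Xie and Zhao \cite{XZ} found the first Oka K3 surfaces. They proved that these form a dense $G_\delta$ set in every deformation space, and conjectured that all K3 surfaces are Oka. They also constructed Oka hyperk\"ahler fourfolds carrying three Lagrangian fibrations. Their conjecture was proved by OpenAI \cite{OAIK3}. Building on that proof, An, Du, Guo, Wang and Xie obtained a local characterization of Oka manifolds of any dimension \cite{ADGWX}, which they applied to families of Lie groups and to certain Hilbert schemes, among other spaces \cite{ADGWX2}. For hyperk\"ahler manifolds, non-hyperbolicity and the vanishing of the Kobayashi pseudometric were studied by ergodic methods in \cite{VErg,KLV}. Kamenova and Lu \cite{KL} proved dominability by $\bC^{2n}$ in the presence of a Lagrangian fibration with no multiple fibers in codimension one.

Ergodicity spreads the Oka property from one manifold to a dense $G_\delta$ set, but it does not reach a prescribed manifold. For that purpose one needs an \emph{open} set of Oka structures. We construct such a set in every deformation class with $b_2\geq6$.

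By a \emph{hyperk\"ahler manifold} we mean a simply connected compact K\"ahler manifold $X$ whose holomorphic $2$-forms are the multiples of a symplectic form $\sigma$. Its Picard rank satisfies $\rho(X)\leq b_2(X)-2$. Equality holds for only countably many members of a deformation class, all of them projective.

\begin{mainthm}\label{main:all}
Let $X$ be a hyperk\"ahler manifold with $b_2(X)\geq6$ and $\rho(X)<b_2(X)-2$. Then $X$ is Oka, and so is every sufficiently small deformation of $X$.
\end{mainthm}

All known hyperk\"ahler manifolds have $b_2\geq7$. The theorem thus applies to O'Grady's sixfolds and tenfolds and to the two infinite series. It applies equally to deformation types that may remain to be discovered. Since an Oka manifold is a holomorphic image of the affine space of the same dimension \cite{FSurj}, we obtain the following consequences.

\begin{maincor}\label{main:cor}
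Consider hyperk\"ahler manifolds of dimension $2n$ with $b_2\geq6$.
\begin{enumerate}
\item Every nonprojective one is Oka.
\item In every local Kuranishi family, the Oka locus contains a dense open subset with countable complement.
\item Every one of non-maximal Picard rank is the image of a holomorphic map from $\bC^{2n}$.
\end{enumerate}
\end{maincor}

An automorphism is \emph{parabolic} if its action on $H^2(X,\bZ)$ has infinite order and has a unipotent power. The open set mentioned above is provided by the next result.

\begin{mainthm}\label{main:open}
Let $X_0$ be a projective hyperk\"ahler manifold with a Lagrangian fibration $f:X_0\to\bP^n$ and a parabolic automorphism which permutes the fibers of $f$. Then all sufficiently small deformations of $X_0$ are Oka.
\end{mainthm}

We quote several results from recent preprints. Theorem~\ref{main:open} uses the criterion of \cite{ADGWX} and the absence of multiple fibers in codimension one \cite{KOS,KV}. Theorem~\ref{main:all} uses in addition the hyperk\"ahler SYZ theorem \cite{EM,OAISYZ} and the fact that the base of a projective Lagrangian fibration is $\bP^n$ \cite{OAIBase}. For the known deformation types these last two statements were proved earlier; see \cite{MR,MO} for O'Grady's examples. For K3 surfaces, Theorem~\ref{main:all} is contained in \cite{OAIK3}.

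We expect every hyperk\"ahler manifold to be Oka, but we do not prove this. When $b_2\geq6$, the only case left open here is that of a projective manifold of maximal Picard rank with no Lagrangian fibration; see Rem.~\ref{rem:fibered}.

\section{Strategy and plan}
The smooth fibers of $f$ contain many entire curves. On a general deformation of $X_0$, a curve which follows a fiber drifts away from it. We cancel the drift by inserting, at regular intervals, discs which leave the fiber, travel along lines of $\bP^n$ and come back. Only finitely many compact pieces are used, so all of them survive a small deformation. The order in which they are inserted is chosen afterwards, and depends on the deformation.

Section~\ref{sec:open} recalls the criterion of \cite{ADGWX} and derives two ways of producing Oka open subsets. The second one is a variant of the propagation along discs used in \cite{OAIK3,ADGWX}.

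Section~\ref{sec:charts} contains the analysis. A finite supply of discs cannot be expected to cancel the drift to infinite order in one step, so we cancel it only to a fixed finite order. This yields an entire curve with a product neighborhood whose width decays like a small negative power of the parameter. We then pass to a branched cover and insert finitely many more discs. The resulting curves approach the original one fast enough to stay in its neighborhood, and they move in a large family. The reader may compare the first step with Arnold's normal forms near elliptic curves \cite{Arnold}, and the second with the smoothing of combs in \cite{KMM}. No Diophantine condition is needed.

In Section~\ref{sec:model} we construct the discs in a flat model, by explicit rational functions, and show that they can cancel any drift. In Section~\ref{sec:fibration} we transplant them to $X_0$ and prove Theorem~\ref{main:open}. The sections over lines used there are related to those of \cite{BKV,KL} and to Shafarevich--Tate twists \cite{AR}. In Section~\ref{sec:periods} we deduce Theorem~\ref{main:all} from Ratner's theory, following Verbitsky \cite{VErg,VErr} as Xie and Zhao do.

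\section{Entire curves and Oka open subsets}\label{sec:open}
Let $W$ be a complex manifold of dimension $N$. We call $x$ a \emph{spanned point} of $W$ if there are a neighborhood $U$ of $x$ and holomorphic maps $h_1,\dots,h_N:U\times\bC\to W$, with $h_j(y,0)=y$, such that the vectors $\partial_th_j(x,0)$ form a basis of $T_xW$.

\begin{thm}[{\cite[Lem.~2.1 and Th.~1.9]{ADGWX}}]\label{thm:lap}
Suppose that every point of $W$ has a connected neighborhood in which all points outside a proper closed analytic subset are spanned points of $W$. Then $W$ is Oka.
\end{thm}

\begin{lem}\label{lem:family}
Let $\cP$ be a ball, let $F:\bC\times\cP\to W$ be holomorphic, and let $F':\bC\times\cP\to TW$ be its derivative in the first variable.
\begin{enumerate}
\item If $F'$ is a submersion at $(z,a)$, then $F(z,a)$ is a spanned point of $W$.
\item If $F$ is a surjective submersion and $F'$ is a submersion at one point, then $W$ is Oka.
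\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose a basis of $T_{F(z,a)}W$ consisting of vectors close to $F'(z,a)$, and extend them to local vector fields. Lift these through $F'$ to holomorphic maps $y\mapsto(z_j(y),a_j(y))$, and put $h_j(y,t)=F(z_j(y)+t,a_j(y))$.

(2) The critical set $\Sigma$ of $F'$ is a proper analytic subset. Near any point of $W$, the submersion $F$ has a local section $s$ whose image is not contained in $\Sigma$. By (1), the points outside $s^{-1}(\Sigma)$ are spanned, and Theorem~\ref{thm:lap} applies.
\end{proof}

We will use the following standard gluing lemma twice.

\begin{lem}\label{lem:glue}
Let $D_1,\dots,D_J\subset\bC$ be disjoint closed discs. Let $c_j(z,v)$ be $\bC^N$-valued functions, holomorphic and bounded by $\eps$ on fixed neighborhoods of $\partial D_j\times\{0\}$ in $\bC\times\bC^N$. For small $\eps$ there are holomorphic maps $u$ on $\bP^1\setminus\bigcup D_j$ and $u_j$ on the interior of $D_j$, continuous up to the boundary and of size $O(\eps)$, such that
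\[
u(\infty)=0,\qquad u=u_j+c_j(z,u_j)\quad\text{on }\partial D_j.
\]
They differ by $O(\eps^2)$ from the solution of the linear problem $u-u_j=c_j(z,0)$. They depend holomorphically on any parameters on which the $c_j$ depend holomorphically.
\end{lem}

\begin{proof}
By the Plemelj formulas, a H\"older function $\psi$ on $\bigcup\partial D_j$ has a unique decomposition $\psi=u-u_j$ with $u(\infty)=0$, and the operators $\psi\mapsto u,u_j$ are bounded. The map $\psi\mapsto(c_j(z,u_j))_j$ has size and Lipschitz constant $O(\eps)$ on a fixed small ball. We take its fixed point.
\end{proof}

A \emph{disc} in a manifold $X$ is a map to $X$ which is holomorphic near the closed unit disc. By Siu's theorem \cite{Siu}, graphs of holomorphic maps from Stein manifolds have Stein neighborhoods, on which vector fields can be extended and integrated. This has two familiar consequences. First, a disc $\varphi(z)$ extends to a holomorphic map $\varphi(z,v)$, for $v$ near $0\in\bC^N$, which is locally biholomorphic in $v$. Second, if $X$ is a fiber of a smooth family, then a holomorphic map from a neighborhood of a compact convex set to $X$ extends to a holomorphic family of maps to the nearby fibers.

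\begin{lem}\label{lem:hull}
Let $W$ be an Oka open subset of a complex manifold $X$. The union $\widehat W$ of all discs in $X$ with boundary in $W$ is an Oka open subset containing $W$.
\end{lem}

\begin{proof}
Constant discs show that $W\subset\widehat W$. Any $x\in\widehat W$ is the center $\varphi(0)$ of a disc with boundary in $W$, and the extension $\varphi(z,v)$ shows that $\widehat W$ is open.

Choose a closed annulus around the unit circle and a closed ball around $v=0$ whose product is mapped into $W$. This product is holomorphically convex in $\bC^*\times\bC^N$ and is a retract of it. So we can approximate $\varphi$ on it by a holomorphic map $\widetilde\varphi:\bC^*\times\bC^N\to W$ \cite[Th.~5.4.4]{FBook}. Near $\{|z|=1,\ v=0\}$ we have $\varphi(z,v)=\widetilde\varphi(z,v+c(z,v))$, with $c$ as small as we wish.

For $a=(a_0,a_1)$ in a small ball of $\bC^N\times\bC^N$, apply Lem.~\ref{lem:glue} to $c(z,a_0+a_1z+v)$ on the unit circle, and put
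\[
F(z,a)=\begin{cases}\varphi(z,a_0+a_1z+u_1(z)),&|z|\leq1,\\ \widetilde\varphi(z,a_0+a_1z+u(z)),&|z|\geq1.\end{cases}
\]
This is a holomorphic family of entire curves in $\widehat W$. On the unit disc it is close to $\varphi(z,a_0+a_1z)$. Hence for some $a$ we have $F(0,a)=x$, and $F'$ is a submersion at $(0,a)$. Thus every point of $\widehat W$ is spanned, and Theorem~\ref{thm:lap} applies.
\end{proof}

\section{Systems of charts and the Oka property}\label{sec:charts}

\subsection{A criterion}\label{subsec:criterion}
Let $V=\bC^N$, with a constant holomorphic symplectic form $\omega$ and a vector $e\neq0$. We regard $\lambda=\omega(e,\cdot)$ both as a linear function and as a constant $1$-form. Put
\[
\sd=4N+2,\qquad m=3\sd-1.
\]
Let $\cJ$ be the space of polynomial maps $V\to V$ of degree at most $m$, with a Hermitian norm. We identify it with the space of $m$-jets at $0$, and write $\iota\in\cJ$ for the identity map. Viewing its elements as vector fields, we define
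\[
\fh=\{Y\in\cJ\mid \mathcal L_Y\omega=0,\ \mathcal L_Y\lambda=0\}.
\]
So $\fh$ consists of the Hamiltonian fields $Y\in\cJ$ for which $\lambda(Y)$ is constant.

Let $B\subset V$ be a closed ball centered at $0$. A finite set $\cY$ of vector fields holomorphic near $B$ is \emph{positively spanning} if the jets $j^mY$, $Y\in\cY$, lie in $\fh$ and generate $\fh$ as a convex cone. This property is stable under small perturbations of the jets within $\fh$. It implies that, for some $c_0>0$,
\begin{equation}\label{eq:span}
\min_{Y\in\cY}\re\langle p,j^mY\rangle\leq-c_0|p|\qquad\text{for all }p\in\fh.
\end{equation}

Let $P_0$ be the polynomial of degree at most $4N+1$ with $P_0(j)=0$ and $P_0'(j)=1$ for $j=0,\dots,2N$. For $0<r<1/8$, put
\[
D=\{|w|\leq r\},\qquad A=\{r/3\leq|w|\leq r\},\qquad D_j=\{|z-j|\leq2r/3\}.
\]
We fix $r$ so small that $P_0$ is injective near each $D_j$, maps $D_j$ into the interior of $D$, and maps $\partial D_j$ into the interior of $A$. We also view $D$ as a disc in the torus $E=\bC/\bZ[i]$.

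Let $X$ be a complex manifold of dimension $N$ with a holomorphic symplectic form $\sigma$. A \emph{family of charts} is a smooth map $(w,\xi)\mapsto\Psi(w,\xi)\in X$, where $w$ is a complex variable and $\xi\in V$, such that each $\Psi_w=\Psi(w,\cdot)$ is locally biholomorphic. The $V$-valued functions
\[
\cA=-(d\Psi_w)^{-1}\dw\Psi,\qquad \cE=(d\Psi_w)^{-1}\partial_w\Psi
\]
are holomorphic in $\xi$. A curve $w\mapsto\Psi(w,\xi(w))$ is holomorphic if and only if
\begin{equation}\label{eq:dbar}
\dw\xi=\cA(w,\xi).
\end{equation}

Fix a positively spanning set $\cY$ and a constant $C_0$. In the next definition, maps are defined near the indicated compact sets and norms are $C^2$-norms on these sets.

\begin{defn}\label{def:system}
An \emph{$\eta$-system} on $(X,\sigma)$ consists of a family of charts $\Psi:E\times2B\to X$ and of holomorphic maps $G_Y:D\times B\to X$, $Y\in\cY$, with the following properties.
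\begin{enumerate}
\item $\|\Psi_w^*\sigma-\omega\|<\eta$, $\ \|\eta\cE-e\|<\eta$ and $\|\cA\|<\eta^2$.
\item On $A\times B$ we have $G_Y(w,\xi)=\Psi(w,\xi+\rho_Y(w,\xi))$, where $\rho_Y$ is smooth and
\[
\|\rho_Y-\eta Y(\xi)/w\|<C_0\eta^2.
\]
\end{enumerate}
\end{defn}

The form $G_Y(w,\cdot)^*\sigma$ depends holomorphically on $w$, and it is $O(\eta)$-close to $\omega$ on $\partial D$. By the maximum principle, $G_Y$ is a family of charts when $\eta$ is small.

\begin{prop}\label{prop:criterion}
There are $\eta_0,c>0$, depending only on $(V,\omega,e)$, $B$, $\cY$ and $C_0$, with the following property. If $X$ carries an $\eta$-system with $\eta<\eta_0$, then some Oka open subset of $X$ contains $\Psi_0(\{|\xi-\xi_*|<c\eta\})$ for some $\xi_*\in B$.
\end{prop}

The rest of this section proves the proposition. All constants depend only on the data just listed, and $\eta$ is small.

\subsection{Bounded jets along a cylinder}
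Let $\chi(w)$ be a smooth function with support in the interior of $D$ and equal to $1$ on $\{|w|\leq r/2\}$. Define a family of charts $\Psi^Y$ on $E\times B$ by $G_Y$ for $|w|\leq r/2$, by $\Psi(w,\xi+\chi\rho_Y)$ for $w\in A$, and by $\Psi$ elsewhere. Its coefficient is $\cA^Y=-\eta(\dw\chi)Y/w+O(\eta^2)$. By the Cauchy--Pompeiu formula,
\begin{equation}\label{eq:mean}
\iint_E\cA^Y(w,\xi)\,d\!\re w\,d\!\im w=\pi\eta Y(\xi)+O(\eta^2).
\end{equation}

Let $Z=\bC/\bZ$ and $y=\im w$. The $k$-th \emph{row} of $Z$ is $\{|y-k|\leq\frac12\}$, and we put $Z_k=\{|y|\leq k+\frac12\}$. A sequence $(Y_k)_{k\neq0}$ in $\cY$ defines a family of charts $\Psi^\bullet$ on $Z\times B$: we use $\Psi^{Y_k}$ on row $k$ and $\Psi$ on row $0$. Let $\cA^\bullet$ be its coefficient. For $\zeta$ in a fixed small ball around $\iota$ in $\cJ$, we write $\cA^\bullet(w,\zeta)\in\cJ$ for the $m$-jet of $u\mapsto\cA^\bullet(w,\zeta(u))$. This function of $(w,\zeta)$ has $C^1$-norm $O(\eta)$.

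\begin{lem}\label{lem:jets}
The sequence $(Y_k)$ can be chosen so that the equation $\dw\zeta=\cA^\bullet(w,\zeta)$ has a smooth solution $\zeta:Z\to\cJ$ with $\zeta=\iota+O(\eta)$ uniformly on $Z$.
\end{lem}

\begin{proof}
For a function $\psi$ on $Z$, let $\psi^0(y)$ be its mean on the horizontal circle of height $y$. The kernel $\kappa(w)=\cot\pi w+i\operatorname{sgn}y$ is locally integrable, has mean zero on these circles, and decays like $e^{-2\pi|y|}$. The operator
\[
T\psi=\kappa*\psi-2i\int_0^y\psi^0
\]
is a right inverse of $\dw$. On functions supported in $Z_k$ it is bounded, uniformly in $k$, for the norm $\|\psi\|_k=\sup_{Z_k}e^{k-|y|}|\psi|$.

Starting from $\zeta_{-1}=\iota$ and $Z_{-1}=\emptyset$, we construct inductively the fields $Y_{\pm k}$ and solutions of
\begin{equation}\label{eq:truncated}
\zeta_k=\iota+T\bigl(\mathbf 1_{Z_k}\cA^\bullet(\cdot,\zeta_k)\bigr).
\end{equation}
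For such a solution $\zeta_k-\zeta_k^0=O(\eta)$. The mean $\zeta_k^0$ equals $\iota$ at $y=0$, has Lipschitz constant $O(\eta)$, and is constant on each of the two ends outside $Z_k$. Let $s_k^\pm$ be these two constant values, and let $p_k^\pm$ be the orthogonal projection of $s_k^\pm-\iota$ to $\fh$. The inductive assertions are
\begin{equation}\label{eq:induction}
\|\zeta_k-\zeta_{k-1}\|_k\leq C_1\eta,\qquad |p_k^\pm|\leq C_2\eta,\qquad |s_k^\pm-\iota|\leq2C_2\eta.
\end{equation}
We will choose $C_1$, then $C_2$, and then take $\eta$ small in terms of $C_2$. Implied constants below do not depend on $C_2$ or $k$.

Assume \eqref{eq:induction} up to $k$. On row $\pm j$ with $j\leq k$, we have $\zeta_j=s_j^\pm+O(\eta)$, and $\zeta_k-\zeta_j=O(\eta)$ by summing a geometric series. Hence
\begin{equation}\label{eq:global-bound}
|\zeta_k-\iota|\leq2C_2\eta+O(\eta)\quad\text{on }Z.
\end{equation}

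\emph{Step 1: adding two rows.} For any choice of $Y_{\pm(k+1)}$, the difference $\delta=\zeta_{k+1}-\zeta_k$ has to solve
\[
\delta=T\bigl(\mathbf 1_{Z_{k+1}}\cA^\bullet(\cdot,\zeta_k+\delta)-\mathbf 1_{Z_k}\cA^\bullet(\cdot,\zeta_k)\bigr).
\]
At $\delta=0$ the argument of $T$ is $O(\eta)$ and is supported in the new rows. Its Lipschitz constant for $\|\cdot\|_{k+1}$ is $O(\eta)$. The contraction principle gives a solution with $\|\delta\|_{k+1}\leq C_1\eta$, for a suitable $C_1$. This also constructs $\zeta_0$, which satisfies \eqref{eq:induction} because $\cA=O(\eta^2)$ on row $0$.

Let now $k\geq0$. Since $\delta$ decays exponentially away from the new rows, the integral of $|\cA^\bullet(\cdot,\zeta_{k+1})-\cA^\bullet(\cdot,\zeta_k)|$ over $Z_k$ is $O(\eta^2)$. Together with \eqref{eq:mean} and \eqref{eq:global-bound}, this gives
\begin{equation}\label{eq:step}
s_{k+1}^\pm=s_k^\pm\mp2\pi i\eta\,j^mY_{\pm(k+1)}+O((C_2+1)\eta^2).
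\end{equation}

\emph{Step 2: the component along $\fh$.} Apply \eqref{eq:span} to a suitable imaginary multiple of $p_k^\pm$ to choose $Y_{\pm(k+1)}$. For small $\eta$, \eqref{eq:step} then gives
\[
|p_{k+1}^\pm|^2\leq|p_k^\pm|^2-c_0\eta|p_k^\pm|+O(\eta^2),\qquad |p_{k+1}^\pm|\leq|p_k^\pm|+O(\eta).
\]
The first inequality shows that $|p_k^\pm|$ does not increase when it exceeds a fixed multiple of $\eta$. By the second one, $|p_{k+1}^\pm|\leq C_2\eta$ if $C_2$ is large enough.

\emph{Step 3: the component transverse to $\fh$.} Put $F(w,u)=\Psi^\bullet(w,\zeta_{k+1}(w)(u))$. By \eqref{eq:dbar}, its $m$-jet at $u=0$ depends holomorphically on $w$ in the interior of $Z_{k+1}$. The same is then true of the $(m-1)$-jets of the forms
\[
F(w,\cdot)^*\sigma\qquad\text{and}\qquad\eta\,\sigma(\partial_wF,d_uF).
\]
Their means over horizontal circles are therefore independent of the height.

We compare the heights $\frac13$ and $\pm(k+\frac43)$. On these circles $\Psi^\bullet=\Psi$, and $\partial_w\zeta_{k+1}=O(1)$ by interior elliptic estimates. By Def.~\ref{def:system}(1), the two jets are $\zeta_{k+1}^*\omega+O(\eta)$ and $\zeta_{k+1}^*\lambda+O(\eta)$. Moreover $\zeta_{k+1}$ is $O(\eta)$-close to $\iota$ on the first circle and to $s=s_{k+1}^\pm$ on the second. Hence $s^*\omega=\omega+O(\eta)$ and $s^*\lambda=\lambda+O(\eta)$ as $(m-1)$-jets. In other words, the linear map $Y\mapsto(\mathcal L_Y\omega,\mathcal L_Y\lambda)$, whose kernel is $\fh$, takes the value $O(\eta+|s-\iota|^2)$ at $s-\iota$.

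By \eqref{eq:step}, $|s-\iota|=O((C_2+1)\eta)$. So the distance from $s-\iota$ to $\fh$ is $O(\eta)$, and it is at most $C_2\eta$ if $C_2$ is large enough. This proves \eqref{eq:induction} for $k+1$.

By \eqref{eq:induction} and \eqref{eq:global-bound}, the $\zeta_k$ converge locally uniformly to a solution with the required bound. It is smooth by elliptic regularity.
\end{proof}

\subsection{A thin neighborhood}
We write $\jb w=(1+|w|^2)^{1/2}$, and $|u|_\infty$ for the maximum norm on $V$. Fix $\varrho>0$ such that the polydisc $\{|u|_\infty\leq8\varrho\}$ lies in $\frac12B$.

\begin{lem}\label{lem:thin}
There is a holomorphic family of charts
\[
\Phi:\{(w,u)\in\bC\times V\mid |u|_\infty<\varrho\jb w^{-1/\sd}\}\longrightarrow X
\]
with $\Phi(0,u)=\Psi(0,u+O(\eta))$. There are also holomorphic families of charts $\widetilde G_Y$ on $D\times\{|u|_\infty<\varrho/2\}$ such that, for $w\in A$,
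\begin{equation}\label{eq:new-gates}
\widetilde G_Y(w,u)=\Phi\bigl(w,u+\eta Y(u)/w+O(\eta^2)\bigr).
\end{equation}
The error terms are holomorphic.
\end{lem}

\begin{proof}
Consider the family of charts $\widetilde\Psi(w,u)=\Psi^\bullet(w,\zeta(w)(u))$ on $\bC\times\{|u|_\infty\leq8\varrho\}$. Its coefficient is
\[
\widetilde\cA=(d_u\zeta)^{-1}\bigl(\cA^\bullet(w,\zeta(u))-\dw\zeta(u)\bigr).
\]
It is $O(\eta)$, and by Lem.~\ref{lem:jets} it vanishes to order $m+1=3\sd$ along $u=0$. We solve $\dw\vartheta=\widetilde\cA(w,u+\vartheta)$ in power series in $u$. For $\psi=\sum_\alpha\psi_\alpha(w)u^\alpha$ with continuous coefficients, put
\[
\|\psi\|_{(s)}=\sum_\alpha(2\varrho)^{|\alpha|}\sup_{w\in\bC}\jb w^{s-|\alpha|/\sd}|\psi_\alpha(w)|.
\]
These norms increase with $s$. They satisfy $\|\psi\psi'\|_{(s+s')}\leq\|\psi\|_{(s)}\|\psi'\|_{(s')}$ and $\|u_i\|_{(1/\sd)}=2\varrho$. The Taylor coefficients of $\widetilde\cA$ are $O(\eta(8\varrho)^{-|\alpha|})$ and vanish for $|\alpha|<3\sd$. Therefore $\vartheta\mapsto\widetilde\cA(w,u+\vartheta)$ maps the ball $\max_i\|\vartheta_i\|_{(1/\sd)}\leq2\varrho$ to the space with norm $\|\cdot\|_{(3)}$, with size and Lipschitz constant $O(\eta)$.

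We define a right inverse of $\dw$ coefficientwise, by the weighted Cauchy kernel
\[
\psi_\alpha\longmapsto\frac1\pi\iint_\bC\frac{\psi_\alpha(w')}{w-w'}\Bigl(\frac{1+\bar w'w}{1+|w'|^2}\Bigr)^{p}d\!\re w'\,d\!\im w',\qquad p=\lceil|\alpha|/\sd\rceil.
\]
The weight has modulus at most $(\jb w/\jb{w'})^p$. If $|\psi_\alpha|\leq\jb w^{|\alpha|/\sd-3}$, the integral is thus at most $C\jb w^{p-1}\leq C\jb w^{(|\alpha|-1)/\sd}$, with $C$ independent of $\alpha$. So this operator is bounded from $\|\cdot\|_{(3)}$ to $\|\cdot\|_{(1/\sd)}$. The contraction principle gives a solution with $\|\vartheta\|_{(1/\sd)}=O(\eta)$.

By \eqref{eq:dbar}, the map $\Phi(w,u)=\widetilde\Psi(w,u+\vartheta(w,u))$ is holomorphic for $|u|_\infty<2\varrho\jb w^{-1/\sd}$. On the domain of the lemma $d_u\vartheta=O(\eta)$ by Cauchy's estimates, so $\Phi$ is a family of charts there.

The disc $2D$ lies in row $0$. On it we have $\Phi=\Psi(w,\Xi(w,u))$, with $\Xi=u+O(\eta)$ and $\dw\Xi=\cA(w,\Xi)=O(\eta^2)$. Subtracting a Cauchy transform, we find a holomorphic map $\Xi_0=\Xi+O(\eta^2)$. Put $\widetilde G_Y(w,u)=G_Y(w,\Xi_0(w,u))$. Then \eqref{eq:new-gates} follows from Def.~\ref{def:system}(2). Its error term is holomorphic because $\Phi$ and $\widetilde G_Y$ are holomorphic families of charts.
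\end{proof}

\subsection{Branched covers}
\begin{proof}[Proof of Prop.~\ref{prop:criterion}]
Since $\fh$ contains the constant fields, we can choose $Y_1,\dots,Y_N\in\cY$ such that the vectors $v_j=Y_j(0)$ form a basis of $V$. Put $Y_{N+j}=Y_j$ and $v_{N+j}=v_j$. With $\Pi(z)=\prod_{j=0}^{2N}(z-j)$, consider the polynomials
\[
P_a(z)=P_0(z)+\Pi(z)^2\Bigl(a_0+\sum_{j=1}^{2N}\frac{a_j}{z-j}\Bigr).
\]
They have degree at most $\sd$ and vanish at $0,\dots,2N$. Their derivatives are $P_a'(0)=1$ and $P_a'(j)=1+a_j\Pi'(j)^2$ for $j\geq1$. We take $a$ in a fixed small ball $\cP$, so that $P_a$ has the mapping properties required of $P_0$ in \S~\ref{subsec:criterion}.

Apply Lem.~\ref{lem:glue} on $D_1,\dots,D_{2N}$ to the transitions \eqref{eq:new-gates}, with $Y=Y_j$ and $w=P_a(z)$. We obtain $u$ and $u_j$, holomorphic in $a$, with
\begin{equation}\label{eq:core}
\begin{gathered}
u=\eta U+O\bigl(\eta^2/\jb z\bigr),\qquad u_j=\eta\Bigl(U-\frac{v_j}{P_a(z)}\Bigr)+O(\eta^2),\\
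U(z,a)=\sum_{k=1}^{2N}\frac{v_k}{P_a'(k)(z-k)}.
\end{gathered}
\end{equation}
After shrinking $\cP$, these estimates can be differentiated in $a$. Since $\jb{P_a(z)}^{1/\sd}=O(\jb z)$, the point $(P_a(z),u)$ lies in the domain of $\Phi$ for every $z$ outside the discs. Thus
\[
F(z,a)=\begin{cases}\widetilde G_{Y_j}(P_a(z),u_j(z,a)),&z\in D_j,\ 1\leq j\leq2N,\\ \Phi(P_a(z),u(z,a)),&\text{otherwise},\end{cases}
\]
defines a holomorphic map $F:\bC\times\cP\to X$.

We claim that $F$ is a submersion everywhere. Fix $z$, and let $k\geq1$ be an index with $z\notin D_k$. The vector $\partial_k=\partial/\partial a_k-(z-k)^{-1}\partial/\partial a_0$ is bounded and annihilates $P_a(z)$. By \eqref{eq:core}, it sends $u(z,a)$, or $u_j(z,a)$ if $z\in D_j$, to
\[
-\eta\,\frac{\Pi'(k)^2}{P_a'(k)^2}\,\frac{v_k}{z-k}+O\bigl(\eta^2/\jb z\bigr).
\]
(At $z=j$ this follows by continuity.) At most one index is excluded and each $v_k$ occurs twice, so these vectors span $V$. Since $\Phi$ and $\widetilde G_Y$ are families of charts, the claim follows. In particular $W=F(\bC\times\cP)$ is open.

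At $z=0$ we have
\[
(U,\partial_zU)(0,a)=-\sum_{k=1}^{2N}\frac1{P_a'(k)}\Bigl(\frac{v_k}k,\frac{v_k}{k^2}\Bigr).
\]
The $2N$ vectors $(v_k/k,v_k/k^2)$ form a basis of $V\times V$. So $a\mapsto(u,\partial_zu)(0,a)$ is a submersion. As $P_a(0)=0$ and $P_a'(0)=1$, the map $F':\bC\times\cP\to TW$ is a submersion at $(0,0)$. By Lem.~\ref{lem:family}, $W$ is Oka.

Finally, Lem.~\ref{lem:thin} and \eqref{eq:core} give $F(0,a)=\Psi(0,\xi_0+\eta U(0,a)+O(\eta^2))$, where $\xi_0=O(\eta)$ is independent of $a$. Since $U(0,\cdot)$ is a fixed submersion, the argument of $\Psi_0$ covers a ball of radius $c\eta$.
\end{proof}

\section{Rational curves in a flat model}\label{sec:model}
Let now $V=\bC^n\times\bC^n$, with coordinates $(x,\beta)$ and $\omega=\sum dx_i\wedge d\beta_i$. We identify $V$ with $T^*\bC^n\subset T^*\bP^n$, the base coordinate being $\beta$. A dot denotes the standard bilinear pairing. Fix an invertible symmetric matrix $M$ and a vector $\gamma$ with $\gamma\cdot M^{-1}\gamma=-1$, and put $e=(\gamma,0)$.

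\begin{defn}
A \emph{gate} is a family of rational curves
\[
R(z,\xi)=(R^x,R^\beta)=\xi+ze+\sum_{j=1}^J\frac{(\mu_jMv_j(\xi),\,v_j(\xi))}{z-z_j(\xi)}
\]
of the following kind. We have $\mu_j\in\{0,1\}$; the maps $z_j$ and $v_j$ are holomorphic near $\xi=0$; the $z_j(0)$ are distinct; and $v_j(0)\neq0$. Moreover there are constants $c_j\in\bC^n$ and $\eps_j\in\bC$ such that the function $y_j=R^x-\mu_jMR^\beta-c_j$, which is regular at $z_j$, satisfies
\begin{equation}\label{eq:gate}
y_j(z_j)=0,\qquad \partial_zy_j(z_j)\cdot v_j=\eps_j.
\end{equation}
The gate is \emph{nondegenerate} if, at $\xi=0$, these equations have invertible Jacobian in the unknowns $(z_j,v_j)_j$. Its \emph{field} is $Y=\sum_j(\mu_jMv_j,v_j)$.
\end{defn}

As $z\to\infty$ we have
\begin{equation}\label{eq:expansion}
R(z,\xi)=\xi+ze+Y(\xi)/z+O(z^{-2}).
\end{equation}
Choose a linear form $h$ on $\bC^n$ with $h(v_j(0))\neq0$, and identify $dh$ with its vector of coefficients. Near the $j$-th pole we put
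\begin{equation}\label{eq:alpha}
\alpha_j=y_j-\eps_j\,dh/h(R^\beta).
\end{equation}

\begin{lem}\label{lem:symplectic}
The map $(\alpha_j,R^\beta)$ extends across $z=z_j(\xi)$ to a holomorphic map into $T^*\bP^n$. The maps $R(z,\cdot)$ are symplectic away from the poles, and $j^mY\in\fh$.
\end{lem}

\begin{proof}
Assume that $h=\beta_1$. In the coordinates $t_1=1/\beta_1$ and $t_i=\beta_i/\beta_1$ on $\bP^n$,
\[
\alpha\cdot d\beta=-(\alpha\cdot\beta)\frac{dt_1}{t_1}+\sum_{i\geq2}\alpha_i\frac{dt_i}{t_1}.
\]
Along $R$, the function $t_1$ has a simple zero on $z=z_j(\xi)$. By \eqref{eq:gate}, both $\alpha_j$ and $\alpha_j\cdot R^\beta=y_j\cdot R^\beta-\eps_j$ vanish there. This proves the first assertion.

Since $M$ is symmetric and $d\log h$ is closed, $R^*\omega=d(\alpha_j\cdot dR^\beta)$. So $R^*\omega$ is holomorphic across the poles. Its coefficients are entire in $z$, and by \eqref{eq:expansion} they converge as $z\to\infty$. Liouville's theorem gives $R^*\omega=(\xi+ze)^*\omega$. The terms in $1/z$ of this identity say that $\mathcal L_Y\omega=0$ and $d(\lambda(Y))=0$.
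\end{proof}

\begin{prop}\label{prop:gates}
Let $\mathcal G\subset\bC^n\setminus\{0\}$ be a nonempty Zariski-open set. There are finitely many nondegenerate gates with two poles and with $v_1(0),v_2(0)\in\mathcal G$, whose fields are positively spanning.
\end{prop}

\begin{proof}
We take $\mu_1=0$ and $\mu_2=1$. In the symplectic coordinates $p=x$, $q=\beta-M^{-1}x$, the components of $e$ satisfy $e_p\cdot e_q=1$. After a linear change of $p$ and the dual change of $q$, we may assume that $e=(e_1,e_1)$, where $e_1$ is the first basis vector. The choice of $c_1,c_2$ amounts to the choice of the point $o\in V$ where the two affine subspaces $x-\mu_jM\beta=c_j$ meet. Write $\xi-o=(p,q)$ and
\[
R-o=\Bigl(p+ze_1+\frac{r_p}{z-z_2},\ q+ze_1+\frac{r_q}{z-z_1}\Bigr).
\]
Put $\delta=z_1-z_2$, $a=p+z_1e_1$ and $b=q+z_2e_1$. The first equations in \eqref{eq:gate} give $r_p=-\delta a$ and $r_q=\delta b$. The remaining ones become
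\[
\delta b_1+a\cdot b=\eps_1,\qquad \delta a_1-a\cdot b=\eps_2.
\]
They say that $(z_1,z_2)$ is a critical point of $\delta\,a\cdot b-\eps_1z_1-\eps_2z_2$. If $H(\xi)$ is the critical value, then
\[
Y=(r_p,r_q)=(-\partial_qH,\partial_pH),\qquad \lambda(Y)=\delta(a_1+b_1)=\eps_1+\eps_2.
\]

First take $\eps_1=-\eps_2=\eps$, and put $\ell=q_1-p_1$ and $Q=\sum_{i\geq2}p_iq_i$. Then $b_1=-a_1=(\ell-\delta)/2$, and $\delta$ is a critical point of $\delta\bigl(Q-\eps-(\delta-\ell)^2/4\bigr)$. Hence
\[
\delta=\frac{2\ell+S}3,\qquad S^2=\ell^2+12(Q-\eps),\qquad H=\frac23\ell(Q-\eps)-\frac{\ell^3}{54}+\frac{S^3}{54}.
\]
The solution is nondegenerate when $\delta S\neq0$. These solutions are parametrized by $o$ and the value of $S$ at $\xi=0$. Each of $a$ and $b$ is a dominant function of these parameters. So the parameters for which we obtain a nondegenerate gate with residues in $\mathcal G$ form a nonempty Zariski-open set.

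Let $\Theta$ be a complex linear form on $\fh$ such that $\re\Theta(j^mY)\geq0$ for all nondegenerate two-pole gates with residues in $\mathcal G$. It suffices to prove that $\Theta=0$. Indeed, the jets then generate $\fh$ as a convex cone, and so do finitely many of them.

The elements of $\fh$ with $\lambda(Y)=0$ are the jets of the fields whose Hamiltonian depends only on the $2n-1$ variables $\ell,p_i,q_i$, $i\geq2$. On them, $\Theta$ is given by $H\mapsto(\mathcal DH)|_{\xi=0}$, where $\mathcal D$ is a differential operator with constant coefficients in these variables. For the gates above, this number is a rational function of $(o,S)$ with nonnegative real part. It is therefore constant. Changing $S$ to $-S$, we find that $\mathcal D(S^3)=0$ for all $\eps$.

Suppose that $\mathcal D\neq0$. Let $k$ be its order and $\mathcal D_k$ its principal symbol. The polynomial $S^{2k-3}\mathcal D(S^3)$ restricts on $\{S^2=0\}$ to a nonzero multiple of $\mathcal D_k(\nabla S^2)$. Every point of $\bC^{2n-1}$ lies on this hypersurface for some $\eps$. The map $\nabla S^2$ is a linear isomorphism which does not depend on $\eps$. So $\mathcal D_k=0$, a contradiction.

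Thus $\Theta$ is a multiple of $Y\mapsto\lambda(Y)$. By nondegeneracy we can perturb $\eps_2$ in one of our gates, so that $\lambda(Y)=\eps_1+\eps_2$ takes any small complex value. Hence $\Theta=0$.
\end{proof}

The following observation will remove a topological obstruction.

\begin{lem}\label{lem:cluster}
Let $R$ be a nondegenerate gate with $J$ poles and field $Y$, and let $k\geq1$. There is a gate with $kJ$ poles whose residues are arbitrarily close to those of $R$, each repeated $k$ times with the same $\mu_j$. Its field is arbitrarily close to $kY$ near $\xi=0$.
\end{lem}

\begin{proof}
Replacing each $c_j$ by $c_j+t\gamma$ translates the poles by $t$ and does not change the residues. Write \eqref{eq:gate} for $k$ copies of $R$ translated by $t,2t,\dots,kt$. The terms coupling different copies are $O(1/t)$, so the implicit function theorem applies for large $t$.
\end{proof}

\section{Lagrangian fibrations and their deformations}\label{sec:fibration}
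Let $f:X_0\to\bP^n$ be a Lagrangian fibration of a projective hyperk\"ahler manifold, and let $\Delta$ be its set of critical values. A covector $\alpha\in T_b^*\bP^n$ defines, through $\sigma$, a vector field along $f^{-1}(b)$. The time-one flows give a holomorphic additive action $x\mapsto\alpha\cdot x$ of $T^*\bP^n$ on $X_0$; see \cite[Prop.~3.2]{XZ}. It is transitive on the smooth fibers. The stabilizers form a local system $\Lambda$ of lattices, whose local sections are closed holomorphic $1$-forms. We choose signs so that
\begin{equation}\label{eq:action}
(\alpha\cdot S)^*\sigma=S^*\sigma+d\alpha
\end{equation}
for a local section $S$ of $f$ over $\bP^n\setminus\Delta$ and a $(1,0)$-form $\alpha$.

\subsection{Sections over lines}
By \cite{KOS,KV}, the fibers of $f$ outside a subset of codimension two have a component of multiplicity one. So $f$ has local holomorphic sections outside that subset. We call a line $l\subset\bP^n$ \emph{good} if it avoids that subset, if it meets $\Delta$ transversally at smooth points, and if $f^{-1}(l)$ is smooth. A general line through any point $b_0\notin\Delta$ is good.

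Fix $b_0\notin\Delta$ and affine coordinates $b$ centered at $b_0$. Choose a small ball $U\ni b_0$ on which there is a holomorphic Lagrangian section $S_*$. We also write $\Lambda$ for the group of sections of the local system on $U$. Let $\Lambda'\subset\Lambda$ be generated by the elements $T\Gamma-\Gamma$, where $\Gamma\in\Lambda$ and $T$ is in the monodromy group. Since $H^1(X_0,\bQ)=0$, Deligne's invariant cycle theorem shows that $\Lambda'$ has finite index. By Zariski's theorem, the monodromy group is unchanged by restriction to a good line.

A \emph{cone} around a line $l\ni b_0$ is the union $\cC$ of the punctured lines $l_\nu\setminus\{b_0\}$, where $l_\nu\ni b_0$ and the direction $\nu$ lies in a small polydisc $\mathcal N$ centered at the direction of $l$. It is biholomorphic to $\bC\times\mathcal N$. We choose a linear form $h$ which does not vanish on these directions.

\begin{lem}\label{lem:sections}
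Let $l\ni b_0$ be a good line.
\begin{enumerate}
\item There is a coset of $\Lambda'$ in $\Lambda$ with the following property. For each $\Gamma$ in it, $f$ has a holomorphic section over some cone around $l$ which near $b_0$ has the form $s\cdot S_*$, where $s$ is a multivalued holomorphic $1$-form with monodromy $\Gamma$ around $b_0$.
\item There are a cone $\cC$ around $l$, two $\bR$-independent numbers $\eps^{(1)},\eps^{(2)}$, and automorphisms $\tau_1,\tau_2$ of $f^{-1}(\cC)$ which are locally given by the action of holomorphic $1$-forms. Near $b_0$, the form giving $\tau_i$ is $\eps^{(i)}d\log h$ plus a form with bounded coefficients.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Remove from $l$ small discs around $b_0$ and around the points of $l\cap\Delta$, and call the result $l'$. Near the points of $l\cap\Delta$, choose holomorphic sections. On the circle around $b_0$, take $S_*$ translated by a loop of class $\Gamma$. The obstruction to extending these sections smoothly over $l'$ lies in
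\[
H^2(l',\partial l';\Lambda)\cong H_0(l',\Lambda)=\Lambda/\Lambda'.
\]
It depends on $\Gamma$ by translation, so it vanishes for $\Gamma$ in a coset of $\Lambda'$. For such $\Gamma$, transversality lets us extend the result to a smooth section $S$ over a thin cone $\cC$, holomorphic near $\Delta$.

Write locally $S=\alpha\cdot S'$ with $S'$ holomorphic, taking $\alpha=0$ near $\Delta$. The forms $\bar\partial\alpha$ patch to a $\bar\partial$-closed $(0,1)$-form on $\cC$ with values in $T^*\bP^n$. As $\cC$ is Stein, it equals $\bar\partial\alpha'$ for a global smooth $(1,0)$-form $\alpha'$. The section $(-\alpha')\cdot S$ is holomorphic and has the same monodromy as $S$.

(2) Put $l^\circ=l\setminus(\Delta\cup\{b_0\})$. Let $\tau$ be a smooth section of $T^*\bP^n/\Lambda$ over $l^\circ$ with compact support. Extend it to a neighborhood of $l$, so that it vanishes near $\Delta$ and near $b_0$. The forms $d\tau$ and $\bar\partial\tau$ are well defined. By Stokes' theorem, the number
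\[
I(\tau)=\int_{l_\nu}d\tau=\int_{l_\nu}\bar\partial\tau
\]
does not depend on $\nu$.

The restriction of $T^*\bP^n$ to a line is $\mathcal O(-2)\oplus\mathcal O(-1)^{n-1}$. It has no sections, and integration identifies its $H^1$ with $\bC$. Let $\chi_0$ be a cut-off function supported in $U$ and equal to $1$ near $b_0$. For $\eps=\pm I(\tau)/2\pi i$ with the appropriate sign, the form $\bar\partial\tau+\eps\,\bar\partial\chi_0\wedge d\log h$ has class zero on every $l_\nu$. It vanishes near $b_0$, so it extends to the partial compactification $\bP^1\times\mathcal N$ of $\cC$ in the blow-up of $b_0$. Since $\mathcal N$ is Stein, it equals $\bar\partial\alpha$ there, for a smooth section $\alpha$ of the pullback of $T^*\bP^n$. After shrinking $\mathcal N$, the section $\tau+\eps\chi_0\,d\log h-\alpha$ defines an automorphism of the required form.

It remains to see that the numbers $I(\tau)$ do not lie on a real line through $0$. Suppose that $\re(cI(\tau))=0$ for all $\tau$, with $c\neq0$. Let $S$ be a smooth section of $f$ over $l^\circ$. By \eqref{eq:action}, $I(\tau)$ is the period of $\sigma$ on the compact cycle $\tau\cdot S-S$. The sections $\tau$ represent all of $H^1_c(l^\circ,\Lambda)\cong H_1(l^\circ,\Lambda)$. By the Leray spectral sequence, these cycles and the $2$-cycles of a fiber generate $H_2(f^{-1}(l^\circ),\bR)$. Hence $\re(c\sigma)$ is exact on $f^{-1}(l^\circ)$.

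Its class on the projective manifold $f^{-1}(l)$ is then a combination of divisor classes, and so has type $(1,1)$. This forces $\sigma$ to vanish on $f^{-1}(l)$, which is impossible because $\dim f^{-1}(l)=n+1$.
\end{proof}

\subsection{Construction of a system}
Assume now that $g$ is a parabolic automorphism permuting the fibers of $f$. After replacing $g$ by a power, it preserves $\sigma$ and acts by translations on the smooth fibers \cite[Th.~3.6 and Prop.~3.8]{AVPar}. Over $U$ it is thus the action of a closed holomorphic $1$-form $\tau_g$.

For $c\in\bC^n=T^*_{b_0}\bP^n$, let $c^\flat$ be the element of $\Lambda\otimes\bR$ with value $c$ at $b_0$. Then
\begin{equation}\label{eq:betti}
\tau_g(b)-\tau_g(b_0)^\flat(b)=Mb+O(|b|^2).
\end{equation}
The matrix $M$ is symmetric because the left-hand side is closed. It is the differential at $b_0$ of the Betti map of $g$, that is, of the coordinates of $\tau_g(b)$ in a basis of $\Lambda$. Amerik and Cantat \cite[Th.~A]{AC} proved that this map is generically of maximal rank. We choose $b_0$ so that $M$ is invertible, and we use this $M$ in Section~\ref{sec:model}.

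For positive integers $K$ and $L$, define
\[
\phi(x,\beta)=(Lx)\cdot S_*(\beta/K),\qquad \beta/K\in U.
\]
Then $\phi^*(K\sigma/L)=\omega$, and $\phi(x+\Gamma(\beta/K)/L,\beta)=\phi(x,\beta)$ for $\Gamma\in\Lambda$.

\begin{prop}\label{prop:construction}
There are a ball $B$, a positively spanning set $\cY$ and a constant $C_0$ with the following property. For every small $\eta$ there is $K$ such that, for all large $L$, the manifold $(X_0,K\sigma/L)$ carries an $\eta$-system with $\Psi_0=\phi$.
\end{prop}

\begin{proof}
\emph{Step 1: the gates.} Apply Prop.~\ref{prop:gates}, with $\mathcal G$ consisting of directions of good lines through $b_0$. Consider one of the resulting gates, and take $k=[\Lambda:\Lambda']$ copies of each of its two poles. By Lem.~\ref{lem:sections}(1), we can attach to these $2k$ poles holomorphic sections $S_j=s_j\cdot S_*$, over cones around the corresponding lines, whose monodromies add up to zero. Indeed, if we use the same section for all copies of a pole, the sum lies in $\Lambda'$, and we can correct it by changing one section. Shrink the cones so that Lem.~\ref{lem:sections}(2) also holds on them.

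By Lem.~\ref{lem:cluster}, we can replace the gate by a gate $R$ with $2k$ poles, whose residues point into these cones. If the approximations are close enough, the fields of the new gates form a positively spanning set $\cY$.

Choose disjoint small closed discs $\Delta_j$ centered at the $z_j(0)$, and then a small ball $B$, so that the following holds for all our gates. For $\xi\in2B$, the pole $z_j(\xi)$ lies in the concentric disc $\frac14\Delta_j$, and $R^\beta(\Delta_j,\xi)$ lies in the $j$-th cone. We fix $C_0$ larger than the constant in the estimate of $R(w/\eta,\xi)-\xi-we/\eta-\eta Y/w$ by $O(\eta^2)$ on $A\times B$, which follows from \eqref{eq:expansion}.

From now on $\eta$ is fixed, and so small that the $\Delta_j$ lie in $\{|z|<r/4\eta\}$. We write $o(1)$ for a function, holomorphic in $\xi$, which tends to zero with all its derivatives on the compact set considered when first $L\to\infty$ and then $K\to\infty$.

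\emph{Step 2: the family $\Psi$.} Choose $\Gamma',\Gamma''\in\Lambda$ with $\Gamma'/L\to\gamma^\flat/\eta$ and $\Gamma''/L\to(i\gamma)^\flat/\eta$ as $L\to\infty$. For $\xi=(x,\beta)$, put
\[
\Psi(w,\xi)=\phi\Bigl(x+\frac{(\re w)\Gamma'(\beta/K)+(\im w)\Gamma''(\beta/K)}L,\ \beta\Bigr).
\]
This family is $\bZ[i]$-periodic in $w$. On bounded sets it has the form
\begin{equation}\label{eq:psi-model}
\Psi(w,\xi)=\phi(\xi+we/\eta+o(1)).
\end{equation}
So Def.~\ref{def:system}(1) holds for large $K$ and $L$.

\emph{Step 3: filling the poles.} Fix a gate $R$ and one of its poles. Take $\tau_1,\tau_2$ and $h$ for the corresponding cone, and choose integers $k_1,k_2=O(L/K+1)$ such that
\[
k_1\eps^{(1)}+k_2\eps^{(2)}=L\eps_j/K+O(1).
\]
With $b=R^\beta/K$ and $\alpha_j$ as in \eqref{eq:alpha}, define
\[
T_j(z,\xi)=g^{\mu_jKL}\Bigl((L\alpha_j)\cdot\tau_1^{k_1}\tau_2^{k_2}S_j(b)\Bigr).
\]
By Lem.~\ref{lem:symplectic}, this is a holomorphic map $\Delta_j\times2B\to X_0$.

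On the collar $\Delta_j\setminus\frac12\Delta_j$, the function $R^\beta$ is bounded, so $b\in U$. There $T_j=\phi(x',R^\beta)$, where
\begin{align*}
x'&=\alpha_j+\eps_j\,dh/h(R^\beta)+s_j(b)/L+\mu_jK\tau_g(b)+o(1)\\
&=R^x-c_j+\mu_jK\tau_g(b_0)^\flat(b)+s_j(b)/L+o(1).
\end{align*}
The second line uses \eqref{eq:alpha} and \eqref{eq:betti}. Subtract from $x'$ a period $\Gamma(b)/L$, where $\Gamma\in\Lambda$ is chosen so that $\Gamma/L\to\mu_jK\tau_g(b_0)^\flat-c_j^\flat$. We obtain
\[
T_j=\phi\bigl(R^x+s_j(b)/L+o(1),\,R^\beta\bigr).
\]

Let $\Gamma_j\in\Lambda$ be the monodromy of $s_j(b)$ as $z$ runs through $\partial\Delta_j$. By Step~1, $\sum_j\Gamma_j=0$. The multivalued function
\[
\theta=\frac1{2\pi i}\sum_j\Gamma_j(b)\log(z-z_j(0))
\]
is therefore single-valued outside a disc containing all the $\Delta_j$. The map $\phi(R^x+\theta/L,R^\beta)$ is well defined for $|z|\leq2r/\eta$ outside the discs $\frac12\Delta_j$. On the $j$-th collar, $(s_j(b)-\theta)/L$ is single-valued and is $o(1)$.

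We can thus interpolate on the collars with a cut-off function of $z$. This gives a smooth map $G'(z,\xi)$, holomorphic in $\xi$, which equals $T_j$ on $\frac12\Delta_j$. Elsewhere it is locally of the form $\phi(R+o(1))$, and this expression is single-valued for $|z|\geq r/4\eta$.

\emph{Step 4: correction.} By Lem.~\ref{lem:symplectic}, $d_\xi R$ is invertible. Hence $\partial_{\bar z}G'+d_\xi G'\cdot\cA'=0$, where $\cA'=0$ on the discs $\frac12\Delta_j$ and $\cA'=o(1)$ everywhere. The Cauchy transform and the contraction principle give a solution $\vartheta=o(1)$ of $\partial_{\bar z}\vartheta=\cA'(z,\xi+\vartheta)$ near $\{|z|\leq r/\eta\}\times B$. The map
\[
G_Y(w,\xi)=G'\bigl(w/\eta,\ \xi+\vartheta(w/\eta,\xi)\bigr)
\]
is holomorphic near $D\times B$. On $A\times B$ it equals $\phi(R(w/\eta,\xi)+o(1))$. Comparison with \eqref{eq:psi-model} and the choice of $C_0$ give Def.~\ref{def:system}(2).
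\end{proof}

\subsection{The Oka property}
\begin{proof}[Proof of Theorem~\ref{main:open}]
Take $B,\cY,C_0$ from Prop.~\ref{prop:construction}, and then $\eta_0,c$ from Prop.~\ref{prop:criterion}. Choose an $\eta$-system on $X_0$ with $\eta<\eta_0$. We take $L$ so large that every ball of radius $c\eta L/4$ in $\bC^n$ contains a fundamental domain of $\Lambda_b$ for all $b\in U$, after shrinking $U$ if necessary. Then, for $\xi_*\in B$, the set $\phi(\{|\xi-\xi_*|<c\eta/2\})$ contains $f^{-1}(U')$ for some nonempty open set $U'\subset U$.

Let $(X_t)$ be the Kuranishi family of $X_0$, with total space $\mathcal X$. The symplectic form extends to the nearby fibers, and so does the system, as we now check. The maps $G_Y$ deform by Siu's theorem. For $w$ near a point $w_0\in E$, the chart $\Psi_w$ is the composition of $\Psi_{w_0}$ with a map close to the inclusion. So $\Psi$ deforms locally in $w$. Two local deformations differ by maps of $V$ close to the identity, and we patch them by averaging their local inverses with a partition of unity on $E$. The inequalities in Def.~\ref{def:system} are strict. Hence $X_t$ carries an $\eta$-system for all small $t$.

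Suppose that $t_\nu\to0$ and that no $X_{t_\nu}$ is Oka. Prop.~\ref{prop:criterion} gives Oka open subsets $W_\nu\subset X_{t_\nu}$ and centers $\xi_\nu\in B$. We may assume that the $\xi_\nu$ converge. Say that a point of $X_0$ is \emph{absorbed} by $(W_\nu)$ if it has a neighborhood in $\mathcal X$ whose intersection with $X_{t_\nu}$ lies in $W_\nu$ for all large $\nu$. By the first paragraph, all points of $f^{-1}(U')$ are absorbed, for some nonempty open set $U'\subset U$.

A disc in $X_0$ can be deformed to a disc in a nearby fiber passing through any point of $\mathcal X$ close to its center. So if its boundary is absorbed by $(W_\nu)$, then its center is absorbed by the sequence $(\widehat W_\nu)$ of Lem.~\ref{lem:hull}.

Let $x\in X_0$ with $f(x)\notin\Delta$. Choose a good line $l$ through $f(x)$ and through a point $b'\in U'$ different from $f(x)$. By Lem.~\ref{lem:sections}(1), applied at $b'$, there is a holomorphic section of $f$ over $l\setminus\{b'\}\cong\bC$. After translating it by a holomorphic section of $T^*\bP^n$ over this affine line, we may assume that it passes through $x$. Its restriction to a large disc has boundary in $f^{-1}(U')$. Thus $x$ is absorbed by $(\widehat W_\nu)$.

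Every remaining point of $X_0$ is the center of a small disc whose boundary avoids $f^{-1}(\Delta)$. So every point of $X_0$ is absorbed by the sets obtained by applying Lem.~\ref{lem:hull} twice to the $W_\nu$. By compactness, these Oka sets equal $X_{t_\nu}$ for large $\nu$. This is a contradiction.
\end{proof}

\begin{rem}\label{rem:fibered}
The automorphism is not needed to see that $X_0$ itself is Oka. Let $x$ lie over a regular value of $f$. The action of $T^*\bP^n$ gives $n$ vertical families of entire curves near $x$. Translates of the sections of Lem.~\ref{lem:sections}(1), over $n$ cones containing $f(x)$, give $n$ more families, whose directions project to a basis of $T_{f(x)}\bP^n$. So $x$ is spanned, and Theorem~\ref{thm:lap} applies. Compare the dominability theorem of \cite{KL}.
\end{rem}

\section{Period domain and unipotent flows}\label{sec:periods}
Let $X$ be as in Theorem~\ref{main:all}. Put $\sH=H^2(X,\bZ)$, and let $q$ be the Beauville--Bogomolov--Fujiki form, of signature $(3,b_2-3)$. Let $\mathfrak M$ be the connected component of the moduli space of marked manifolds which contains $X$. The period of a point of $\mathfrak M$ is the oriented positive plane $P\subset\sH_\bR$ spanned by $\re\sigma$ and $\im\sigma$. We write $\cC_P\subset P^\perp$ for its positive cone. Let $\mathbf G$ be the identity component of the orthogonal group of $\sH_\bR$, and let $\mathbf\Gamma$ be its intersection with the monodromy group. We use three known results.

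\begin{enumerate}
\item[(a)] \emph{Torelli theorem and K\"ahler cones} \cite{VTor,Markman,AV15,AV17}. The group $\mathbf\Gamma$ has finite index in the orthogonal group of $\sH$. There are a constant $C_X$ and a set of classes $\delta\in\sH$ with $-C_X\leq q(\delta)<0$, called MBM classes, with the following property. The points of $\mathfrak M$ with period $P$ correspond bijectively, through their K\"ahler cones, to the chambers cut out in $\cC_P$ by the hyperplanes $\delta^\perp$ with $\delta\in P^\perp$. An element of $\mathbf\Gamma$ which preserves the period and the K\"ahler cone of a point is induced by an automorphism.
\item[(b)] \emph{Orbit closures} \cite[Th.~2.5]{VErr}. If $P$ is not defined over $\bQ$, there is $v\in\sH$ with $q(v)>0$ such that the closure of $\mathbf\Gamma P$ contains every oriented positive plane through $v$.
\item[(c)] \emph{Ratner's theorem} \cite{Ratner1,Ratner2}. For a unipotent one-parameter subgroup $\mathbf U\subset\mathbf G$, the closure of $\mathbf\Gamma\mathbf U$ is $\mathbf\Gamma\mathbf S$, where $\mathbf S\supset\mathbf U$ is a closed connected subgroup belonging to a countable collection which depends only on $\mathbf\Gamma$.
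\end{enumerate}

\begin{lem}\label{lem:special}
For every $v\in\sH$ with $q(v)>0$, some $X_0\in\mathfrak M$ has a period containing $v$ and satisfies the hypotheses of Theorem~\ref{main:open}.
\end{lem}

\begin{proof}
The lattice $v^\perp$ is indefinite of rank at least five. By Meyer's theorem it contains a primitive isotropic vector $\ell$. The lattice $\{v,\ell\}^\perp/\bZ\ell$ has signature $(1,b_2-4)$, so it contains a primitive vector of square less than $-C_X$. Let $\theta\in\sH$ be a lift of this vector. Choose $\ell'\in v^\perp$ with $q(\ell,\ell')\neq0$.

The span of $\ell,\ell',\theta$ has signature $(1,2)$, and $\{v,\ell,\ell',\theta\}^\perp$ has signature $(1,b_2-5)$. Let $P_0$ be spanned by $v$ and a very general positive real vector of the latter space. The rational classes in $P_0^\perp$ are then the combinations of $\ell,\ell',\theta$. The integral classes in $P_0^\perp\cap\ell^\perp$ form the lattice $\bZ\ell+\bZ\theta$, which contains no MBM class. Changing the sign of $\ell$ if necessary, we assume that $\ell\in\partial\cC_{P_0}$.

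Let $\delta\in P_0^\perp$ be an MBM class, and let $\kappa\in\cC_{P_0}\cap\delta^\perp$ with $q(\kappa)=1$. Decomposing $\ell$ orthogonally along $\kappa$ and $\delta$, we find
\[
q(\ell,\kappa)^2\geq q(\ell,\delta)^2/|q(\delta)|\geq1/C_X.
\]
So the horoball $\{q(\kappa)=1,\ q(\ell,\kappa)<C_X^{-1/2}\}$ lies in a single chamber. Let $X_0$ be the corresponding point of $\mathfrak M$. It is projective by Huybrechts' criterion, and $\ell$ is nef on it. By the SYZ theorem \cite{EM,OAISYZ}, a multiple of $\ell$ defines a Lagrangian fibration. Its base is $\bP^n$ by \cite{OAIBase}.

The unipotent isometry
\[
x\longmapsto x+q(x,\ell)\theta-q(x,\theta)\ell-\tfrac12q(\theta)q(x,\ell)\ell
\]
fixes $\ell$ and $P_0$, and preserves the horoball. A power of it lies in $\mathbf\Gamma$. By (a), this power is induced by an automorphism. It is parabolic, and it permutes the fibers because it fixes $\ell$.
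\end{proof}

The next lemma handles the non-Hausdorff points of $\mathfrak M$, in the manner of \cite{VErr}.

\begin{lem}\label{lem:limit}
Let $P$ be the period of $X$. If the period $P_0$ of $X_0\in\mathfrak M$ lies in the closure of $\mathbf\Gamma P$, then $X$ is isomorphic to arbitrarily small deformations of $X_0$.
\end{lem}

\begin{proof}
Let $\cK\subset\cC_P$ be the K\"ahler cone of $X$. Since $\rho(X)<b_2-2$, some nonzero $\xi\in P^\perp$ is orthogonal to all integral classes in $P^\perp$. By (a), the open cone $\cK'=\cK+\bR\xi$ satisfies $\cK'\cap\cC_P=\cK$. It contains lines, so it contains nonzero points of $\partial\cC_P$. Every sufficiently small horoball based at such a point lies in $\cK$.

Let $\mathbf H\cong\mathrm{SO}^0(1,b_2-3)$ be the identity component of the pointwise stabilizer of $P$, and fix a nontrivial unipotent one-parameter subgroup $\mathbf U_0\subset\mathbf H$. The Lie algebra of $\mathbf H$ is simple. So, if a closed subgroup $\mathbf S$ does not contain $\mathbf H$, the elements $h\in\mathbf H$ with $h\mathbf U_0h^{-1}\subset\mathbf S$ form a proper real analytic subset. By (c), almost every conjugate $\mathbf U$ of $\mathbf U_0$ in $\mathbf H$ satisfies
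\[
\overline{\mathbf\Gamma\mathbf U}=\overline{\mathbf\Gamma\mathbf H}.
\]
Choose such a $\mathbf U$ whose fixed isotropic ray lies in $\cK'$. It preserves the horoballs based at this ray. Hence there is $\kappa\in\cK$ with $q(\kappa)=1$ and $\mathbf U\kappa\subset\cK$.

The stabilizer of the oriented plane $P$ in $\mathbf G$ is $\mathrm{SO}(2)\times\mathbf H$, and its first factor is compact. So the hypothesis provides $s\in\overline{\mathbf\Gamma\mathbf H}$ with $sP=P_0$. After multiplying $s$ on the right by an element of $\mathbf H$, we may assume that $s\kappa$ is a K\"ahler class of $X_0$. Write $s=\lim\gamma_\nu u_\nu$, with $\gamma_\nu\in\mathbf\Gamma$ and $u_\nu\in\mathbf U$.

The manifold $X$, with its marking changed by $\gamma_\nu$, has period $\gamma_\nu P\to P_0$ and K\"ahler class $\gamma_\nu u_\nu\kappa\to s\kappa$. By the local Torelli theorem, $\gamma_\nu P$ is the period of a fiber $X_{t_\nu}$ of the Kuranishi family of $X_0$, with $t_\nu\to0$. The K\"ahler condition is open in families, so $\gamma_\nu u_\nu\kappa$ is also a K\"ahler class of $X_{t_\nu}$ for large $\nu$. By (a), $X\cong X_{t_\nu}$.
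\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:all}]
Since $\rho(X)<b_2-2$, the period of $X$ is not defined over $\bQ$. Take $v$ as in (b), and $X_0$ as in Lem.~\ref{lem:special}. By Theorem~\ref{main:open}, all fibers over a neighborhood of $0$ in the Kuranishi family of $X_0$ are Oka. By Lem.~\ref{lem:limit}, $X$ is one of these fibers. The family is also a Kuranishi family of each of its nearby fibers, so the small deformations of $X$ are Oka as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:cor}]
A manifold of maximal Picard rank is projective, and its period is defined over $\bQ$. The base of a Kuranishi family contains only countably many points with such a period. Assertions (1) and (2) therefore follow from Theorem~\ref{main:all}. Assertion (3) follows from Theorem~\ref{main:all} and \cite{FSurj}.
\end{proof}

\end{document}
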